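\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\calC}{\mathcal C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ls}{\lesssim}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}

\title[Finite-time loss of uniqueness for $\alpha$-SQG equations]{On finite-time loss of uniqueness for the forced generalized surface quasi-geostrophic equations in H\"older spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We show that the inviscid $\alpha$-surface quasi-geostrophic ($\alpha$-SQG) equations lose uniqueness in finite time, even though the datum and the force belong to a class in which they are locally well-posed. For every $\alpha\in(0,1]$, including the SQG equation, we construct a force in $L^q_t\calC^\beta_x$ with $\beta>\alpha$ such that the solution starting from rest blows up at time $1$ and has two different continuations. Both are classical outside a single point of space-time, and both stay in $\calC^\gamma$, where $\gamma<\alpha$ can be prescribed arbitrarily close to $\alpha$. For the Euler equation $\alpha=0$, such a force always produces a unique global solution.
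\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the forced inviscid $\alpha$-surface quasi-geostrophic ($\alpha$-SQG) equations on $\T^2=\R^2/(2\pi\Z)^2$,
\begin{equation}\label{main_eq}
\begin{aligned}
&\pa_t\theta+u\cdot\nabla\theta=f,\quad x\in\T^2,\ t>0,\\
&u=\nabla^\perp(-\Delta)^{-1+\frac\alpha2}\theta,
\end{aligned}
\end{equation}
started from rest,
\begin{equation}\label{main_ini}
\theta(0,x)=0.
\end{equation}
Here $\nabla^\perp=(\pa_{x_2},-\pa_{x_1})$ and $0<\alpha\le1$. The endpoint $\alpha=1$ is the SQG equation, while $\alpha=0$ would give the Euler equation for the vorticity.

On the H\"older scale, the local theory has its threshold at the exponent $\alpha$. For $0<\alpha<1$, Choi, Jung and Kim \cite{CJK} proved local well-posedness in $\calC^{0,\beta}(\R^2)$ for $\beta\in(\alpha,1)$ and strong ill-posedness in $\calC^{0,\alpha}(\R^2)$. For SQG, local well-posedness in $\calC^{1,\delta}$ goes back to Wu \cite{Wu}. In, Kim, Kim and Lee \cite{IKKL} recently extended uniqueness to $\calC^{0,\alpha}$ and to spaces that are logarithmically larger. Singularities have been constructed on the half-plane \cite{Zla} and, for forced generalized SQG equations, in the Sobolev well-posedness regime \cite{CDLM}. Below the threshold, convex integration gives non-unique solutions of SQG, none of which is known to be bounded \cite{BSV,DGR,IL,BJN}. Following Vishik \cite{Vis}, Castro, Faraco, Mengual and Solera \cite{CFMS} proved non-uniqueness for \eqref{main_eq} in all supercritical Sobolev spaces; see also \cite{MS}. In these last works the force is supercritical as well, and the solutions separate at the initial time.

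These results leave open whether the well-posed problem itself remains deterministic. Suppose that the datum and the force lie above the threshold, and that the local solution breaks down. Do they still determine what happens next? Our main result says that they do not. We write $\calC^\beta$ for $\calC^{0,\beta}(\T^2)$ if $\beta<1$, and for $\calC^{1,\beta-1}(\T^2)$ if $1<\beta<2$.

\begin{theorem}[Blow-up followed by non-uniqueness]\label{thm_main}
Let $0<\gamma<\alpha\le1$ and $1\le q<\infty$. There exist $\beta>\alpha$, a force
\[
f\in L^q(0,2;\calC^\beta),
\]
and two weak solutions $\theta^\pm\in\calC([0,2];\calC^\gamma)$ of \eqref{main_eq}--\eqref{main_ini} with the following properties.
\begin{enumerate}
\item[(i)] They coincide on $[0,1]$, they are smooth for $t<1$, and $\int_0^1\|\nabla u^\pm(t)\|_{L^\infty}\,dt=\infty$.
\item[(ii)] $\theta^+(t)\ne\theta^-(t)$ for every $t\in(1,2]$.
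\item[(iii)] They belong to $\calC([0,2]\setminus\{1\};\calC^2)$, and they are $\calC^1$ in $(t,x)$ outside the single point $(t,x)=(1,0)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The class $L^1_t\calC^\beta$ is the natural class of forces for the local theory, since a force enters the Lagrangian estimates of \cite{CJK} only through this norm. For $T<1$, the solution in (i) is the only one in $L^\infty(0,T;\calC^\beta)$. Indeed, any other such solution $\theta$ has Lipschitz velocity, so that
$\frac d{dt}\|\theta-\theta^+\|_{L^2}\le\|\nabla\theta^+\|_{L^\infty}\|\theta-\theta^+\|_{L^2}$.
\end{remark}

\begin{remark}
For $\alpha=0$, a force in $L^1_t\calC^\beta$ gives a unique global solution, so the restriction $\alpha>0$ is necessary. By (iii), both solutions satisfy the exact balance laws for the Hamiltonian and for $\int\Phi(\theta)\,dx$ with any $\Phi\in\calC^1$. No admissibility condition based on these quantities can choose between them.
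\end{remark}

\begin{remark}
To our knowledge, Theorem \ref{thm_main} is the first non-uniqueness result for \eqref{main_eq} in which the datum and the force lie in a well-posedness class and the solutions are continuous. The force is essential to our argument, and $\beta-\alpha$ is small. We do not prove the same statement for a smooth or vanishing force.
\end{remark}

Write $u[\theta]=\nabla^\perp\Lambda^{\alpha-2}\theta$, where $\Lambda=(-\Delta)^{1/2}$, and
\[
L_gw=u[g]\cdot\nabla w+u[w]\cdot\nabla g.
\]
A device of Golovkin \cite{Gol}, revived in \cite{DM}, reduces non-uniqueness for a forced equation to non-uniqueness for its linearization. Our second result supplies the latter. From now on the singular time is moved to $t=0$.

\begin{theorem}[Non-uniqueness for the linearized equation]\label{thm_lin}
Let $\alpha,\gamma,q$ be as above. There exist $\beta>\alpha$ and $\Theta\in\calC([-1,1];\calC^\gamma)$, smooth for $t\ne0$ and $\calC^1$ outside $(t,x)=(0,0)$, such that $\Theta(-1)=0$ and
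\[
\pa_t\Theta+u[\Theta]\cdot\nabla\Theta\in L^q(-1,1;\calC^\beta),\qquad\int_{-1}^0\|\nabla u[\Theta]\|_{L^\infty}\,dt=\infty.
\]
Moreover, there is $w\in\calC^1([-1,1];\calC^3)$ that solves $\pa_tw+L_\Theta w=0$ for $t\ne0$, with $w(t)=0$ for all $t\le0$ and $w(t)\ne0$ for all $t>0$.
\end{theorem}

The function $\Theta$ is a superposition of nested oscillating layers, in the spirit of the cascades of C\'ordoba and Mart\'inez-Zoroa \cite{CM}; see also \cite{CDLM}. Each layer is almost a sinusoidal shear flow. Adding a perpendicular wave of the same wavelength costs the force very little, because the sum is again almost steady. Yet it turns the origin into a hyperbolic point, which compresses the next layer by any power we like. After the singular time the process runs backward, and the layers disappear from the finest to the coarsest.

The function $w$ is handed from each layer to the next coarser one, whose instability amplifies it. The difficulty is that $w$ must solve its equation exactly, while the removal of a layer lasts so many turnover times that we have no useful description of $w$ afterward. We do not attempt one. Instead we steer $w$ by adding to $\Theta$ tiny pulses that depend on $w$. A pulse can give $w$ a component along any prescribed function, at a polynomial cost. We use pulses to feed the instability, and also to store a copy of $w$ at a high frequency, where it cannot be damped. Iterated interactions of Fourier modes are a familiar tool in control theory \cite{AS}, and the high-high-to-low expansion behind our pulses is the one used in \cite{BSV}. The instability is that of Meshalkin and Sinai \cite{MeS}, studied for SQG in \cite{FS}, and we localize it by Grenier's method \cite{Gre}.

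\subsubsection*{Notations}
Constants and exponents $C,C_j$, and the constants implicit in $\ls$ and $\simeq$, may depend on $\alpha,\gamma,q$ and on the number of derivatives involved. They never depend on the layer index $n$ or on the large parameters $S_0,Q$. The operators $\Lambda^d$ annihilate constants, $B_r$ is the ball of radius $r$ about the origin, $\xi^\perp=(\xi_2,-\xi_1)$, and $\langle g,h\rangle=\int_{\T^2}gh\,dx$.

\subsubsection*{Outline of the paper}
Section \ref{sec_pre} collects three Fourier lemmas. Section \ref{sec_blow} constructs the singular solution and bounds its flow map. Section \ref{sec_non} constructs $w$ and proves both theorems.

\section{Fourier estimates}\label{sec_pre}

We first record how $\Lambda^d$ acts on a wave packet.

\begin{lemma}\label{lem_packet}
Let $m(\xi)=|\xi|^d$ with $|d|\le2$, let $\xi\in\R^2$ and $1\le\mu\le|\xi|$, and let $g\in\calC^\infty_c(B_1)$ satisfy $\|\nabla^ig\|_{L^\infty}\le C_i\mu^i$ for all $i$. For $N\ge3$, set
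\[
r=\Lambda^d(ge^{i\xi\cdot x})-e^{i\xi\cdot x}\sum_{|\nu|<N}\frac{\pa^\nu m(\xi)}{\nu!}(-i\pa_x)^\nu g.
\]
Then $\|r\|_{\calC^j}\ls|\xi|^{j+4}(\mu/|\xi|)^N$. If $\xi$ and $g$ depend on $t$, with $|\dot\xi|\le|\xi|^2$ and with $\pa_tg/|\xi|$ satisfying the same bounds as $g$, then $\|\pa_tr\|_{\calC^j}\ls|\xi|^{j+6}(\mu/|\xi|)^{N-1}$.
\end{lemma}

\begin{proof}
The Fourier coefficient of $r$ at $k\in\Z^2$ is a constant times $(m(k)-P_\xi(k))\hat g(k-\xi)$, where $P_\xi$ is the Taylor polynomial of $m$ at $\xi$ and $m(0):=0$. Considering the cases $|k-\xi|\le|\xi|/2$ and $|k-\xi|>|\xi|/2$ separately, we find
\[
|m(k)-P_\xi(k)|\ls|\xi|^2(|k-\xi|/|\xi|)^N.
\]
Since $\hat g(\zeta)$ decays faster than any power of $1+|\zeta|/\mu$, summing in $k$ gives the first bound. For the second, we use
\[
\pa_t(ge^{i\xi\cdot x})=(\pa_tg+i\dot\xi\cdot x\,g)e^{i\xi\cdot x},\qquad|\nabla_\xi P_\xi(k)|\ls|\xi|^{d-N}|k-\xi|^{N-1}.\qedhere
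\]
\end{proof}

The next lemma says that four operators of the form $L_v$ connect any two functions, with a polynomial loss.

\begin{lemma}\label{lem_four}
Let $Q$ be large, and let $w,z$ be real and of mean zero, with $H^{30}$ norms at most $Q$ and $L^2$ norms at least $Q^{-1}$. There are real, smooth, mean-zero functions $v_1,\dots,v_4$ such that $\|v_i\|_{\calC^j}\le Q^{C_j}$ for all $j$, and
\[
|\langle L_{v_4}L_{v_3}L_{v_2}L_{v_1}w,z\rangle|\ge Q^{-C}.
\]
\end{lemma}

\begin{proof}
By multilinearity we may use complex $v_i$, and their means play no role. Fix $e\in\Z^2\setminus\{0\}$, a smooth function $g$ and a large integer $M$. Let $v=e^{iMe\cdot x}$ and $v'=ge^{-iMe\cdot x}$. Then
\[
L_vw=iMe^{iMe\cdot x}\big(e\cdot u[w]+|Me|^{\alpha-2}e^\perp\cdot\nabla w\big).
\]
The symmetric bilinear map $(g,w)\mapsto L_gw$ has symbol $-\xi^\perp\cdot\eta\,(|\xi|^{\alpha-2}-|\eta|^{\alpha-2})$. For $\xi=Me+\xi'$, $\eta=-Me+\eta'$ and $\zeta=\xi'+\eta'$, this equals
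\[
(2-\alpha)|e|^{\alpha-4}M^{\alpha-2}(e^\perp\cdot\zeta)(e\cdot\zeta)+O\big(M^{\alpha-3}(1+|\xi'|+|\eta'|)^5\big).
\]
This follows from Taylor's formula if $|\xi'|+|\eta'|\le M/4$, and is trivial otherwise. Hence, for some $c_e\ne0$,
\begin{equation}\label{two}
L_{v'}L_vw=c_eM^{\alpha-1}(\mathcal A_{e,g}w+r),\qquad\mathcal A_{e,g}w:=\pa_e\pa_{e^\perp}(g\,e\cdot u[w]),
\end{equation}
where $\|r\|_{H^j}\ls M^{-1}\|g\|_{H^{j+10}}\|w\|_{H^{j+10}}$. We apply \eqref{two} twice, with $M$ of the order of a large power of $Q$. It thus suffices to find $e,e'$ in a fixed finite set, and $g,g'$ with all $\calC^j$ norms polynomial in $Q$, such that
\begin{equation}\label{goal}
|\langle\mathcal A_{e',g'}\mathcal A_{e,g}w,z\rangle|\ge Q^{-C}.
\end{equation}

Let $G$ be the kernel of $\Lambda^{\alpha-2}$. If $g$ and $g'$ have disjoint supports, the pairing in \eqref{goal} is $\iint g'(x)g(y)\Pi\,dxdy$, where
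\[
\Pi=\big(\pa_{e'}\pa_{e'^\perp}z(x)\big)\,\big(e'\cdot\nabla^\perp\pa_e\pa_{e^\perp}G(x-y)\big)\,\big(e\cdot u[w](y)\big).
\]
Denote by $A^\circ$ the traceless part of a matrix $A$. The hypotheses and interpolation show that $(\nabla^2z)^\circ$ and $u[w]$ have $L^2$ norms at least $Q^{-C}$ and Lipschitz norms $O(Q)$. So there are balls $B$ and $B'$ of radius $r_0=Q^{-C}$, at distance at least $r_0$ from each other, such that $|u[w]|\ge Q^{-C}$ on $B$ and $|(\nabla^2z)^\circ|\ge Q^{-C}$ on $B'$.

Away from the origin we have $\Delta G=c\sum_{k\in\Z^2}|x+2\pi k|^{-2-\alpha}$ with $c>0$, and therefore $\Delta^2G\gtrsim1$. Let $x$ be the center of $B'$. By the divergence theorem there is $y\in B$ with $|\nabla\Delta G(x-y)|\gtrsim r_0$. Since $\nabla\Delta G=2\operatorname{div}(\nabla^2G)^\circ$, each factor of $\Pi$ is then a polynomial in $(e,e')$ with a coefficient of size at least $Q^{-C}$.

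For polynomials of bounded degree, compactness shows that the norm of a product is comparable to the product of the norms. Also, the maximum over a fixed, sufficiently large grid of positive integer points is a norm. So $|\Pi|\ge Q^{-C}$ for some $(e,e')$ in this grid. Near $(x,y)$ the Lipschitz constant of $\Pi$ is at most $Q^C$. Nonnegative bumps $g'$ and $g$, centered at $x$ and $y$ and with radius a large negative power of $Q$, now give \eqref{goal}.
\end{proof}

Finally, we need the instability of a sinusoidal shear flow. On $L^2(\R/2\pi\Z)$, with variable $\vartheta$, define
\[
\mathcal L_0Z=\tfrac i2H(Z\sin\vartheta),
\]
where $H$ is the Fourier multiplier with symbol $H_j=1-(\tfrac14+j^2)^{\frac{\alpha-2}2}$.

\begin{lemma}\label{lem_kol}
The operator $\mathcal L_0$ has an eigenvalue $\mu$ with $\mu_0:=\operatorname{Re}\mu>0$ and a smooth eigenfunction $\Phi$, such that
\[
\|e^{\sigma\mathcal L_0}\|_{H^j\to H^j}\le C_{j,\delta}\,e^{(\mu_0+\delta)\sigma}\quad\text{for all }j\ge0,\ \delta>0,\ \sigma\ge0.
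\]
\end{lemma}

\begin{proof}
On Fourier coefficients, $(\mathcal L_0c)_j=\frac14H_j(c_{j-1}-c_{j+1})$. We have $H_0\le-1$, and $0<H_j<1$ for $j\ne0$. We look for an eigenvector with $c_{-j}=(-1)^jc_j$ and $c_0=1$, and an eigenvalue $p>0$.

Let $\mathcal K$ be the operator on $\ell^2(\{j\ge1\})$ given by the same formula with $c_0$ replaced by $0$. It is real, and skew-adjoint for the weight $H_j^{-1}$. The eigenvalue equations are
\[
(c_j)_{j\ge1}=\tfrac14H_1(p-\mathcal K)^{-1}e_1,\qquad p=\tfrac12|H_0|c_1.
\]
If $\nu$ is the normalized spectral measure of $e_1$ for $-i\mathcal K$, they reduce to
\[
\frac{|H_0|H_1}8\int\frac{d\nu(s)}{p^2+s^2}=1.
\]
The left side tends to $0$ as $p\to\infty$. Since $\int s^2d\nu=H_1H_2/16$, Jensen's inequality shows that its limit as $p\to0$ is at least $2|H_0|/H_2>1$. So there is a positive eigenvalue.

The bounded operator $\mathcal L_0$ is a compact perturbation of multiplication by $\frac i2\sin\vartheta$. Its spectrum in the open right half-plane therefore consists of isolated eigenvalues, and we let $\mu$ be one with the largest real part. The equation $(\mu-\frac i2\sin\vartheta)\Phi=\frac i2(H-1)(\Phi\sin\vartheta)$ shows that $\Phi$ is smooth. The bound for $j=0$ follows from the spectral radius formula. The other bounds follow by induction, because $[\pa_\vartheta,\mathcal L_0]$ is bounded on every $H^j$.
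\end{proof}

\section{Blow-up in $\calC^\beta$ with $\beta>\alpha$}\label{sec_blow}

\subsection{Setup of the layers}
We fix
\[
A=\frac{1000}{\alpha-\gamma},\qquad b=100(A+q),\qquad\beta=\alpha+\frac1{100Aq}.
\]
If $\alpha<1$, we decrease $\beta$, if necessary, so that $\beta<1$. The number $S_0$ is chosen last and is sufficiently large. For $n\ge0$, put $S_{n+1}=S_n^b$ and
\[
\la_n=S_n^{4A},\quad\ell_n=S_n^{-3A},\quad R_n=\la_n\ell_n,\quad\tau_n=S_n^{-1/4},\quad K_n=S_n^{2/\alpha},\quad\kappa_n=S_n^{5/\alpha}.
\]
Also put $\Sigma_n=S_0+\dots+S_n$, $\Sigma_{-1}=0$ and $\tau_{-1}=1/4$. The $n$-th layer will have shear rate $S_n$, frequency $\la_n$ and size $\ell_n$. Note that
\begin{equation}\label{sep}
R_n\ge\kappa_n^{200},\qquad\la_{n-1}^{10}\le S_n^{2/5},\qquad\Sigma_{n-1}\tau_n\ll1,\qquad\tau_n\ll\tau_{n-1}.
\end{equation}

Let $\rho$ be smooth and nondecreasing, with $\rho=0$ on $(-\infty,1]$ and $\rho=1$ on $[2,\infty)$. Define
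\[
h_n(t)=K_{n+1}^{-\rho(t/\tau_n)},\qquad s_n=\frac{\ddot h_n}{S_nh_n},\qquad\zeta_n(t)=1-\rho(t/\tau_{n-1}-1).
\]
Then $s_n$ is supported in $[\tau_n,2\tau_n]$, and
\begin{equation}\label{s_est}
|s_n|\ls S_n^{-1}\tau_n^{-2}\log^2K_{n+1},\qquad|\dot s_n|\ls S_n^{-1/5}.
\end{equation}
We set $F_0=I$ and, for $0\le t\le3\tau_n$,
\[
F_{n+1}=F_nE_n,\qquad\dot E_n=\begin{pmatrix}0&S_n\\s_n&0\end{pmatrix}E_n,\qquad E_n(0)=I.
\]
The columns of $E_n$ are $(h_n,\dot h_n/S_n)$ and $(g_n,\dot g_n/S_n)$, where $g_n=S_nh_n\int_0^th_n^{-2}$. By induction,
\[
F_n=\begin{pmatrix}1&\Sigma_{n-1}t\\0&1\end{pmatrix}\quad\text{for }0\le t\le\tau_{n-1},
\]
so $F_n$ is close to $I$ for $t\le5\tau_n$. For $n\ge1$ and $t\le3\tau_{n-1}$, it follows that
\begin{equation}\label{F_est}
\det F_n=1,\qquad|F_n^{\pm1}|\le\kappa_n,\qquad\xi_n:=\la_nF_n^{-T}e_2\ \text{ satisfies }\ |\xi_n|\simeq\la_nh_{n-1}.
\end{equation}
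We also set $\xi_0=\la_0e_2$.

Let $\chi$ be a radial cut-off with $\chi=1$ on $B_1$ and $\chi=0$ outside $B_2$. With $y=F_n(t)^{-1}x$, the stream function of the $n$-th layer is
\begin{equation}\label{layer}
\psi_n=\chi(y/\ell_n)\Big(s_n\la_n^{-2}\cos(\la_ny_1)-\zeta_nS_n\la_n^{-\alpha}|\xi_n|^{\alpha-2}\cos(\la_ny_2)\Big)
\end{equation}
for $0\le t\le3\tau_{n-1}$, and $\psi_n=0$ for later times. For $t<0$ we set $\psi_n(t,x_1,x_2)=\psi_n(-t,-x_1,x_2)$. This extension is smooth, because it agrees with \eqref{layer} near $t=0$. Finally, let
\[
\theta_n=\Lambda^{2-\alpha}\psi_n,\qquad u_n=\nabla^\perp\psi_n,\qquad\bar\theta=\sum_{n\ge0}\theta_n,\qquad\bar u=u[\bar\theta].
\]
The subscript $<n$ denotes the sum over the layers $0,\dots,n-1$.

Thus the $n$-th layer keeps the frequency $\la_n$ up to time $\tau_{n-1}$. The wave with amplitude $s_{n-1}$ then lowers its frequency by the factor $K_n$, and $\zeta_n$ switches it off. Interpolation gives
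\begin{equation}\label{layer_est}
\|\nabla^j\theta_n\|_{L^\infty}\ls S_n\la_n^{j-\alpha},\qquad\|\nabla^{j+1}u_n\|_{L^\infty}\ls S_n\la_n^j,\qquad\|u_n\|_{L^\infty}\ls\kappa_n^2\la_n^{-1}.
\end{equation}
All layers are even in $x$. For $0\le t\le3\tau_n$, the quadratic part of $\psi_n$ at the origin is $\frac12(S_ny_2^2-s_ny_1^2)$. Hence, by induction,
\begin{equation}\label{affine}
u_{<n}(t,0)=0,\qquad M_n:=\nabla u_{<n}(t,0)=\dot F_nF_n^{-1}\qquad(0\le t\le3\tau_{n-1}).
\end{equation}

\subsection{Estimate of the force}

\begin{proposition}\label{prop_blow}
The function $\bar\theta$ belongs to $\calC([-1,1];\calC^\gamma)$ and vanishes at $t=-1$. It is smooth for $t\ne0$ and $\calC^1$ outside $(0,0)$. Moreover,
\[
\pa_t\bar\theta+\bar u\cdot\nabla\bar\theta\in L^q(-1,1;\calC^\beta),\qquad\int_{-1}^0\|\nabla\bar u\|_{L^\infty}\,dt=\infty.
\]
\end{proposition}

\begin{proof}
The series converges in $\calC^\gamma$ by \eqref{layer_est}, and it is a finite sum for $t\ne0$. For $3\tau_n\le|t|\le\tau_{n-1}$ we have $\pa_2\bar u_1(t,0)=\Sigma_n$. Since $S_n\tau_{n-1}\to\infty$, the integral diverges.

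The residual is $\sum_nf_n$, where
\[
f_n=\pa_t\theta_n+u_{<n}\cdot\nabla\theta_n+u_n\cdot\nabla\theta_{<n}+u_n\cdot\nabla\theta_n.
\]
The term $f_0$ is smooth. By the reflection symmetry, it remains to consider $n\ge1$ and $0\le t\le3\tau_{n-1}$. We drop the index $n$ from the parameters. Let $\eta=\la F^{-T}e_1$, which equals $\la(1,-\Sigma_{n-1}t)$ on the support of $s$.

We apply Lemma \ref{lem_packet} with $\mu=\kappa/\ell$, so that $\mu/|\xi|\ls\kappa^2/R\le\la^{-1/8}$. This gives $\theta_n=\theta^0+\theta^1+r$, where
\[
\theta^0=\chi(y/\ell)\big(s\la^{-2}|\eta|^{2-\alpha}\cos(\la y_1)-\zeta S\la^{-\alpha}\cos(\la y_2)\big),\qquad\|r\|_{\calC^3}+\|\pa_tr\|_{\calC^3}\le\la^{-10}.
\]
The function $\theta^1$ is a finite sum of terms $c(t)(\pa^\nu\chi)(y/\ell)e^{\pm i\la y_j}$ with $|\nu|\ge1$ and $|c|+|\dot c|\ls\kappa^5R^{-1}\la^{-\alpha}$. Both $\theta^0$ and $\theta^1$ are supported in $B_{2\kappa\ell}$. In particular, $\bar\theta$ is $\calC^1$ outside $(0,0)$. The contribution of $r$ to $f_n$ is $O(\la^{-8})$ in $\calC^2$.

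We say that a function has size $a$ if its derivatives of order $j\le2$ are $O(a\la^j)$. Its $\calC^\beta$ norm is then $O(a\la^\beta)$. We estimate the remaining terms in three groups.

\medskip
\paragraph{\bf (i) Transport by the linear flow}
By \eqref{affine}, the operator $\pa_t+M_nx\cdot\nabla$ annihilates $y$, so it acts only on the coefficients. Applied to $\theta^1$, it gives size $\kappa^5R^{-1}\la^{-\alpha}$. Applied to the first wave in $\theta^0$, it gives size $(|\dot s|+\Sigma_{n-1}|s|)\la^{-\alpha}\ls S^{-1/5}\la^{-\alpha}$. In the second wave only $\zeta$ is differentiated, and $|\xi|\simeq\la/K$ on the support of $\dot\zeta$. The $\calC^\beta$ norm of this term is therefore at most
\[
C\tau_{n-1}^{-1}S\la^{-\alpha}(\la/K)^\beta\ls S^{-1/2}\la^{\beta-\alpha}.
\]

\medskip
\paragraph{\bf (ii) Other interactions with the earlier layers}
By \eqref{sep}, \eqref{layer_est} and evenness, we have $|u_{<n}-M_nx|\le S|x|^2$ and $|\nabla\theta_{<n}|\le S|x|$. The derivatives of $u_{<n}$ and $\theta_{<n}$ of order at most three are bounded by $S$. Since $\la\ell^2=R^{-2}$, both $(u_{<n}-M_nx)\cdot\nabla(\theta^0+\theta^1)$ and $u_n\cdot\nabla\theta_{<n}$ have size $\kappa^{10}R^{-1}\la^{-\alpha}$.

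\medskip
\paragraph{\bf (iii) Self-interaction}
The term $u_n\cdot\nabla\theta^1$ has size $\kappa^{10}R^{-1}\la^{-\alpha}$. Since $u_n\cdot\nabla\psi_n=0$, we may replace $\theta^0$ by
\[
\theta^0-|\xi|^{2-\alpha}\psi_n=s\la^{-2}(|\eta|^{2-\alpha}-\la^{2-\alpha})\chi(y/\ell)\cos(\la y_1).
\]
This vanishes unless $t\in[\tau_n,2\tau_n]$. For such $t$, it has size $|s|\Sigma_{n-1}^2\tau_n^2\la^{-\alpha}$, and $u_n$ has size $S/\la$. By \eqref{s_est}, $u_n\cdot\nabla\theta^0$ has size $S_{n-1}^3\la^{-\alpha}$.

\medskip
Since $\la_n^{\beta-\alpha}\le S_n^{1/(25q)}$, these bounds give
\[
\|f_n\|_{L^q_t\calC^\beta}\ls S_n^{1/(25q)}\big(S_n^{-1/5}+S_{n-1}^3\tau_n^{1/q}\big)\ls S_n^{-1/(10q)},
\]
which is summable.
\end{proof}

\subsection{Estimate of the flow map}
For $n\ge1$, let $I_n=[3\tau_n,3\tau_{n-1}]$. On this interval only the layers $0,\dots,n$ are present, and $s_j=0$ for $j\ne n-1$. Gr\"onwall's lemma alone would give an exponential bound for the flow map on $I_n$. We need a polynomial one.

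\begin{lemma}\label{lem_flow}
The flow $\bar X(t,s)$ of $\bar u$ satisfies $\|\nabla\bar X(t,s)\|_{L^\infty}\le\la_n^C$ for all $s,t\in I_n$.
\end{lemma}

\begin{proof}
Suppose that, along a trajectory of $\dot y=\nabla^\perp\Psi$, we have
\begin{equation}\label{aniso}
|\pa_1^2\Psi|\le\mu/\varrho,\qquad|\pa_1\pa_2\Psi|\le\mu,\qquad|\pa_2^2\Psi|\le\mu\varrho
\end{equation}
for some $\varrho\ge1$. Then, for solutions $a$ of the variational equation, $|a_1|+\varrho|a_2|$ grows at a rate of at most $2\mu$, in both time directions. We distinguish three kinds of trajectories.

\medskip
\paragraph{\bf (Case A: the trajectory meets the support of $\psi_n$)}
In the variable $y=F_n^{-1}x$, the stream function is $\Psi=\psi_n+\tilde\psi$, by \eqref{affine}. Here $\tilde\psi$ is $\psi_{<n}$ minus its second-order Taylor polynomial at the origin. For $|y|\le3\ell_n$, we have $|\nabla_y^2\tilde\psi|\ls\kappa_n^4\ell_n\le R_n^{-2}$, and $\nabla_y\tilde\psi$ vanishes at the origin. Since $\psi_n=0$ for $|y|\ge2\ell_n$, the trajectory stays in $\{|y|\le3\ell_n\}$. From \eqref{layer} with $s_n=0$, the derivatives $\pa_{y_2}^2\psi_n$, $\pa_{y_1}\pa_{y_2}\psi_n$ and $\pa_{y_1}^2\psi_n$ are $O(\kappa_n^3)$, $O(\kappa_n^3/R_n)$ and $O(\kappa_n^3/R_n^2)$, respectively. So \eqref{aniso} holds with $\mu=1$ and $\varrho=R_n$.

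\medskip
\paragraph{\bf (Case B: it meets the support of $\psi_{n-1}$, but not that of $\psi_n$)}
Outside $B_{3\ell_{n-1}}$ we have $|\bar u|\ls\Sigma_{n-2}|x|$. By \eqref{sep}, the trajectory stays in $B_{5\ell_{n-1}}$, where $\psi_{<n-1}$ depends only on $x_2$. In the variable $y=F_{n-1}^{-1}x$, the stream function is therefore $\psi_{n-1}$ plus a function of $y_2$, and
\[
|\pa_1^2\Psi|\ls|s_{n-1}|+S_{n-1}R_{n-1}^{-2},\qquad|\pa_1\pa_2\Psi|\ls S_{n-1}R_{n-1}^{-1},\qquad|\pa_2^2\Psi|\ls S_{n-1}.
\]
By \eqref{s_est}, the bounds \eqref{aniso} hold with $\mu\simeq\tau_{n-1}^{-1}\log K_n$ and $\varrho\simeq S_{n-1}/\mu$. The growth over $I_n$ is at most $\varrho K_n^C$.

\medskip
\paragraph{\bf (Case C: it meets neither support)}
Then $|\nabla\bar u|\ls\Sigma_{n-2}$ along the trajectory, and $\Sigma_{n-2}|I_n|\ll1$.

\medskip
Returning to the variable $x$ costs a factor of at most $\kappa_n^2$.
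\end{proof}

\section{Non-uniqueness after the blow-up}\label{sec_non}

We now study smooth, real, mean-zero solutions of
\begin{equation}\label{lin}
\pa_tw+L_{\bar\theta+v}w=0\quad\text{on }I_n,
\end{equation}
where $v$ is a small smooth function of mean zero that we are free to choose.

\subsection{Propagation of regularity}
The $L^2$ norm of $w$ may grow or decay very quickly on $I_n$. Relative to its maximum, however, the higher norms change only polynomially.

\begin{lemma}\label{lem_tame}
There is $C_0\ge10$, and for each $k\ge1$ there are $k^*$ and $C_k$, with the following property. Let $J\subset I_n$ be an interval on which $\|v(t)\|_{\calC^2}\le\la_n^{-C_0}$, and set $Q=\la_n+\sup_J\|v(t)\|_{\calC^{k^*}}$. Then, for all $s,t\in J$ in either order,
\[
\|w(t)\|_{H^k}\le Q^{C_k}\Big(\|w(s)\|_{H^k}+\sup_J\|w\|_{L^2}\Big).
\]
\end{lemma}

\begin{proof}
Differentiating the flow equation and using Duhamel's formula with Lemma \ref{lem_flow}, we get $\|\nabla^j\bar X\|_{L^\infty}\le\la_n^{C_j}$ for all $j\ge1$. The flow of $u[\bar\theta+v]$ is $X=\bar X\circ Y$, where $Y$ is the flow of $(\nabla\bar X)^{-1}u[v]\circ\bar X$. If $C_0$ is large, this vector field has Lipschitz constant at most $1$. Hence $\|\nabla X\|_{L^\infty}\le\la_n^C$. As before, each higher derivative of $X^{\pm1}$ is bounded polynomially in terms of $\la_n$ and finitely many derivatives of $v$.

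Write \eqref{lin} as $D_tw+\mathcal Bw=0$, where
\[
D_t=\pa_t+u[\bar\theta+v]\cdot\nabla,\qquad\mathcal Bw=\nabla(\bar\theta+v)\cdot u[w].
\]
Let $V_1,V_2$ be the push-forwards of $\pa_1,\pa_2$ by $X(t,s)$. They commute with $D_t$, and $\sum_{|\nu|\le k}\|V^\nu w\|_{L^2}$ is equivalent to $\|w\|_{H^k}$ up to a factor $Q^{C_k}$.

The multiplier $u[\cdot]$ is skew-adjoint and of order $\alpha-1\le0$. So $\mathcal B+\mathcal B^*$ is a commutator of order at most $-1$, and $[\mathcal B,V^\nu]$ has order at most $k-1$ for $|\nu|\le k$. The norms of these operators are at most $Q^{C_k}$ if $k^*$ is large. Consequently,
\[
\Big|\frac d{dt}\|V^\nu w\|_{L^2}\Big|\le Q^{C_k}\|w\|_{H^{k-1}},
\]
and the lemma follows by induction on $k$.
\end{proof}

Let $j_1\ge4$ be at least the value of $k^*$ for $k=30$. We call $v$ \emph{admissible} on $I_n$ if
\[
\|v\|_{\calC^{j_1}(I_n\times\T^2)}\le\la_n^{-C_0}.
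\]
There is then a constant $C_1$ such that, for every admissible $v$ and every $t\in I_n$,
\begin{equation}\label{tame30}
\|w(t)\|_{H^{30}}\le\tfrac12\la_n^{C_1}\Big(\|w(3\tau_n)\|_{H^{30}}+\sup_{[3\tau_n,t]}\|w\|_{L^2}\Big).
\end{equation}

\subsection{Pulses}

\begin{lemma}\label{lem_pulse}
There are positive integers $C_2,C_3$ with the following property. Let $Q\ge\la_n$, $\Delta=4Q^{-C_2}$ and $[t_0,t_0+\Delta]\subset I_n$. Suppose that $w(t_0)$ and $z$ satisfy the hypotheses of Lemma \ref{lem_four}. Then there is $v$, supported in $(t_0,t_0+\Delta)\times\T^2$, such that
\[
\|v\|_{\calC^{j_1}_{t,x}}\le Q^{-1},\qquad\|v\|_{\calC^j_{t,x}}\le Q^{C_j}\ \text{ for all }j,\qquad|\langle w(t_0+\Delta),z\rangle|\ge Q^{-C_3}.
\]
On any time interval of length at most $\Delta$ in $I_n$, with this $v$ or with $v=0$, the $L^2$ norm of $w$ changes by a factor of at most $3/2$.
\end{lemma}

\begin{proof}
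Take $v_1,\dots,v_4$ from Lemma \ref{lem_four}, let $\delta=Q^{-C_2}$, and fix $\phi\in\calC^\infty_c(0,1)$ with integral $1$. For $\e\in(0,1)$ and $\sigma\in\{0,1\}^4$, let
\[
v^\sigma=\e\sum_{i=1}^4\sigma_i\,\phi\Big(\frac{t-t_0}\delta-i+1\Big)v_i.
\]
Let $U_i(\sigma_i)$ be the propagator of \eqref{lin} across the $i$-th subinterval of length $\delta$. For $j\le10$, the operator $L_{\bar\theta+v^\sigma}$ has norm at most $Q^C$ from $H^{j+1}$ to $H^j$, and the usual energy estimate in $H^j$ holds with rate $Q^C$. Here $C$ does not depend on $C_2$ or $\e$. So, for large $C_2$, the propagators have norm at most $3/2$ on $H^j$, which proves the last assertion. Duhamel's formula gives, for $j\le8$,
\[
U_i(1)-U_i(0)=-\e\delta\big(L_{v_i}+O(\delta Q^C)\big)\quad\text{as operators from }H^{j+2}\text{ to }H^j.
\]
If $w^\sigma$ is the solution corresponding to $v^\sigma$, it follows that
\[
\sum_\sigma(-1)^{|\sigma|}\langle w^\sigma(t_0+\Delta),z\rangle=\e^4\delta^4\big(\langle L_{v_4}L_{v_3}L_{v_2}L_{v_1}w(t_0),z\rangle+O(\delta Q^C)\big).
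\]
We fix $C_2$ so that the error is less than half of the lower bound in Lemma \ref{lem_four}. We then take $\e$ to be a negative power of $Q$ such that $\|v^\sigma\|_{\calC^{j_1}_{t,x}}\le Q^{-1}$. One of the sixteen functions $v^\sigma$ has the required properties.
\end{proof}

\subsection{Amplification}
The next lemma uses the instability of the $n$-th layer. The bounds on $z$ do not depend on the gain $D$.

\begin{lemma}\label{lem_amp}
Let $D>0$, and let $S_0$ be large in terms of $D$. For $n\ge1$ and $t_0\in[3\tau_n,4\tau_n]$, there is a real mean-zero function $z$ with $\|z\|_{H^{30}}\le\la_n^{31}$ and $\|z\|_{L^2}\ge\la_n^{-1}$, such that every solution of \eqref{lin} with $v=0$ on $[t_0,5\tau_n]$ satisfies
\[
|\langle w(t_0),z\rangle|\le\la_n^{-D}\sup_{[t_0,5\tau_n]}\|w\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We drop the index $n$ from $S,\la,\ell$. For any smooth $\tilde z$,
\begin{equation}\label{dual}
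\frac d{dt}\langle w,\tilde z\rangle=\langle w,\mathcal E\tilde z\rangle,\qquad\mathcal E\tilde z:=\pa_t\tilde z+\bar u\cdot\nabla\tilde z-\Lambda^{\alpha-2}(\nabla^\perp\bar\theta\cdot\nabla\tilde z).
\end{equation}
We construct an approximate solution of $\mathcal E\tilde z=0$ that decays forward in time. With $\mu,\mu_0,\Phi$ from Lemma \ref{lem_kol}, define $\sigma_1$ by $e^{\mu_0\sigma_1}=\la^{D+1}$. Let $t_1=t_0+\sigma_1/S$, so that $t_1\le5\tau_n$. Set
\[
\e=S^{-1/4},\qquad\sigma=S(t_1-t),\qquad X=\la x,\qquad Y=\e X.
\]
The ball $\{|Y|\le1\}$ is contained in $B_{\ell/2}$. There $\psi_n=-S\la^{-2}\cos X_2$. By Lemma \ref{lem_packet}, $\theta_n$ equals $-S\la^{-\alpha}\cos X_2$ on this ball, up to an error that is smaller in $\calC^1$ than any power of $\la^{-1}$. Apart from this error, for $\tilde z$ supported in the ball,
\[
S^{-1}\mathcal E\tilde z=-\pa_\sigma\tilde z+(1-\Lambda_X^{\alpha-2})(\sin X_2\,\pa_{X_1}\tilde z)+p_1\cdot\nabla_X\tilde z-\Lambda_X^{\alpha-2}(p_2\cdot\nabla_X\tilde z),
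\]
where $p_1=\la S^{-1}u_{<n}$ and $p_2=\la^{\alpha-1}S^{-1}\nabla^\perp\theta_{<n}$. By \eqref{sep}, \eqref{layer_est} and \eqref{affine}, the functions $p_1,p_2$ and all their $Y$-derivatives are $O(\e)$ for $|Y|\le1$.

Consider functions $e^{iX_1/2}Z(\sigma,Y,X_2)$, where $Z$ is supported in $\{|Y|\le1\}$ and is $2\pi$-periodic in its last variable. We expand $Z$ in a Fourier series in that variable, and apply Lemma \ref{lem_packet} to the $j$-th harmonic with $\xi=\la(\frac12,j)$ and envelope frequency $\e\la$. For any $N\ge3$, this gives
\[
S^{-1}\mathcal E(e^{iX_1/2}Z)=e^{iX_1/2}\big(-\pa_\sigma Z+\mathcal L_0Z+\e\mathcal L_1Z\big)+O\big(\la^C\e^N\|Z\|_{H^{j(N)}}\big)
\]
in $L^2(\T^2)$, with $C$ independent of $N$. The operator $\mathcal L_1$ collects the terms that contain $p_1$, $p_2$ or a $Y$-derivative. It is a differential operator in $Y$, so it does not enlarge the support in $Y$. It is bounded from $H^{j+N+1}$ to $H^j$, uniformly in $n$ and $\sigma$. These Sobolev norms are taken jointly in $Y$ and the periodic variable.

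Now define
\[
Z_0=e^{\mu\sigma}\chi(2Y)\Phi(X_2),\qquad Z_{i+1}(\sigma)=\int_0^\sigma e^{(\sigma-\sigma')\mathcal L_0}\mathcal L_1Z_i(\sigma')\,d\sigma',\qquad Z=\sum_{i<N}\e^iZ_i.
\]
Then $-\pa_\sigma Z+\mathcal L_0Z+\e\mathcal L_1Z=\e^N\mathcal L_1Z_{N-1}$. Define $\delta>0$ by $e^{\delta\sigma_1}=\e^{-1/2}$, and note that $\delta$ does not depend on $n$ or $S_0$. Lemma \ref{lem_kol} yields
\[
\|Z_i(\sigma)\|_{H^j}\ls e^{(\mu_0+\delta)\sigma}\le\la^{D+1}\e^{-1/2}\qquad(0\le\sigma\le\sigma_1).
\]

Let $\tilde z=\la^{-D-1}\operatorname{Re}(e^{iX_1/2}Z)$. For $N$ large, we have $\|\mathcal E\tilde z\|_{L^2}\le\la^{-D-1}$ on $[t_0,t_1]$. Also $\|\tilde z(t_1)\|_{L^2}\ls\la^{-D-1}$. At time $t_0$, the term $\la^{-D-1}Z_0$ has size $1$, and the other terms are $O(\e^{1/2})$. Thus
\[
\|\tilde z(t_0)\|_{L^2}\simeq(\e\la)^{-1},\qquad\|\tilde z(t_0)\|_{H^{30}}\ls\la^{30}.
\]
Let $z$ be $\tilde z(t_0)$ minus its mean. Since $\tilde z(t_0)$ has small support, $z$ has the stated bounds. Integrating \eqref{dual} over $[t_0,t_1]$ completes the proof.
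\end{proof}

\subsection{Passage through one layer}
We combine the last three lemmas into a statement that can be iterated.

\begin{proposition}\label{prop_step}
There are integers $k\ge30$ and $E$ such that the following holds if $S_0$ is large. Let $n\ge1$ and $m_0>0$, and suppose that the smooth mean-zero datum $w(3\tau_n)$ satisfies
\begin{equation}\label{hyp}
\la_{n+1}^{-E}m_0\le\|w(3\tau_n)\|_{L^2}\le m_0,\qquad\|w(3\tau_n)\|_{H^{2k}}\le\la_{n+1}^Em_0.
\end{equation}
Then there is an admissible $v$, vanishing near the endpoints of $I_n$, whose $\calC^j_{t,x}$ norms are bounded in terms of $\la_n$ and $j$ only, such that the solution of \eqref{lin} and the number $m_1=\sup_{I_n}\|w\|_{L^2}$ satisfy
\begin{gather}
m_1\ge\la_{n+1}^{E+10}m_0,\qquad\sup_{I_n}\|w\|_{H^{30}}\le\la_n^Em_1,\label{gain}\\
\|w(3\tau_{n-1})\|_{L^2}\ge\la_n^{-E}m_1,\qquad\|w(3\tau_{n-1})\|_{H^{2k}}\le\la_n^Em_1.\label{concl}
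\end{gather}
\end{proposition}

\begin{proof}
Put $k=31C_3+1$, and let $m(t)=\sup_{[3\tau_n,t]}\|w\|_{L^2}$. We will fix $E\ge31+C_0+C_1$ at the end of Step 2. The exponents in that step do not depend on $E$, so the choice is not circular.

\medskip
\paragraph{\bf (Step 1: amplification)}
Let $Q=\la_{n+1}^E$ and $t_0=3\tau_n+4Q^{-C_2}$. Take $z$ from Lemma \ref{lem_amp}, with $D$ to be chosen. Apply Lemma \ref{lem_pulse} to $w/m_0$ and $z$ on $[3\tau_n,t_0]$. Together with Lemma \ref{lem_tame}, this gives
\[
|\langle w(t_0),z\rangle|\ge\la_{n+1}^{-E'}m_0,\qquad\|w(t_0)\|_{H^{2k}}\le\la_{n+1}^{E'}m_0,\qquad m(t_0)\le\tfrac32m_0,
\]
for some $E'\ge E+10$ that does not depend on $D$.

Continue with $v=0$, and choose $D=2bE'$, so that $\la_n^D=\la_{n+1}^{2E'}$. By Lemma \ref{lem_amp}, there is a first time $t_*\in(t_0,5\tau_n]$ at which
\[
\|w(t_*)\|_{L^2}=m(t_*)=\la_{n+1}^{E'}m_0.
\]
This proves the first inequality in \eqref{gain}. Lemma \ref{lem_tame} on $[t_0,t_*]$, where $v=0$, gives
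\begin{equation}\label{reset}
\|w(t_*)\|_{H^{2k}}\le2\la_n^{C_{2k}}m(t_*).
\end{equation}
However $v$ is continued after $t_*$, provided that it stays admissible, \eqref{tame30} and \eqref{hyp} give
\begin{equation}\label{reg30}
\sup_{[3\tau_n,t]}\|w\|_{H^{30}}\le\la_n^{C_1}m(t)\qquad(t\ge t_*).
\end{equation}
This proves the second inequality in \eqref{gain}. Neither \eqref{reset} nor \eqref{reg30} involves $E$.

\medskip
\paragraph{\bf (Step 2: storage)}
Let $M=\lceil\la_n^{C_0+C_1+C_k+1}\rceil$, with $C_k$ from Lemma \ref{lem_tame}. Set $Q=M^{31}$ and $\Delta=4Q^{-C_2}$. We define times $\sigma_i$, starting from $\sigma_0=t_*$, at which $\|w(\sigma_i)\|_{L^2}=m(\sigma_i)$.

Suppose that $\sigma_i+\Delta\le3\tau_{n-1}$. By \eqref{reg30}, Lemma \ref{lem_pulse} applies to $w/m(\sigma_i)$ and $z=\cos(Mx_1)$ on $[\sigma_i,\sigma_i+\Delta]$. The pulse is admissible, and by the choice of $k$,
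\begin{equation}\label{stored}
\|w(\sigma_i+\Delta)\|_{H^k}\gtrsim M^k|\langle w(\sigma_i+\Delta),z\rangle|\ge M\,m(\sigma_i).
\end{equation}
We then continue with $v=0$ up to the first time $\sigma_{i+1}$ at which $\|w\|_{L^2}=2m(\sigma_i)$. Since $\sigma_{i+1}>\sigma_i+\Delta$, the pulses are disjoint and the process stops. Let $\sigma$ be the last of the times $\sigma_i$. Then $m_1\le2m(\sigma)$.

All derivatives of $v$ after $t_*$ are polynomial in $M$. So \eqref{reset} and Lemma \ref{lem_tame} on $[t_*,3\tau_{n-1}]$ give
\begin{equation}\label{upper}
\|w(3\tau_{n-1})\|_{H^{2k}}\le\la_n^Cm_1.
\end{equation}

If $\sigma+\Delta>3\tau_{n-1}$, we insert no pulse at $\sigma$, and $\|w(3\tau_{n-1})\|_{L^2}\ge m_1/3$. Otherwise, we apply Lemma \ref{lem_tame} backward in time on $[\sigma+\Delta,3\tau_{n-1}]$, where $v=0$. By \eqref{stored},
\[
Mm_1\ls\la_n^{C_k}\big(\|w(3\tau_{n-1})\|_{H^k}+m_1\big).
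\]
The choice of $M$ forces $\|w(3\tau_{n-1})\|_{H^k}\ge m_1$. The inequality $\|w\|_{H^k}^2\le\|w\|_{L^2}\|w\|_{H^{2k}}$ and \eqref{upper} then yield $\|w(3\tau_{n-1})\|_{L^2}\ge\la_n^{-C}m_1$.

We now fix $E\ge31+C_0+C_1$ larger than the exponent in \eqref{upper}. This gives \eqref{concl}.
\end{proof}

\subsection{Proof of Theorems \ref{thm_main} and \ref{thm_lin}}

\begin{proof}[Proof of Theorem \ref{thm_lin}]
For $N\ge1$, start at time $3\tau_N$ with $w=\cos x_1$ and $m_0=\|\cos x_1\|_{L^2}$. The conclusion \eqref{concl} on $I_n$ is the hypothesis \eqref{hyp} on $I_{n-1}$, with $m_1$ in place of $m_0$. We may therefore apply Proposition \ref{prop_step} on $I_N,I_{N-1},\dots,I_1$ in turn. This produces $v^N$ and $w^N$ on $[3\tau_N,3\tau_0]$.

We multiply $w^N$ by a constant so that $\sup_{I_1}\|w^N\|_{L^2}=1$. The first inequality in \eqref{gain}, applied on $I_{n-1},\dots,I_1$, gives $\sup_{I_n}\|w^N\|_{L^2}\le\la_n^{-E-10}$ for $2\le n\le N$. Hence
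\[
\sup_{I_n}\|w^N\|_{H^{30}}\le\la_n^{-10}\ \ (2\le n\le N),\qquad\sup_{I_1}\|w^N\|_{H^{30}}\le\la_1^E,\qquad\|w^N(3\tau_0)\|_{L^2}\ge\la_1^{-E}.
\]
On each $I_n$, the functions $v^N$ are bounded in every $\calC^j_{t,x}$, and $\pa_tw^N$ is bounded in $H^{29}$. By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence converges on every $I_n$ to a pair $(v,w)$. The function $v$ is smooth for $t>0$, is admissible on each $I_n$, and vanishes to infinite order at $t=3\tau_0$. The function $w$ solves \eqref{lin} and satisfies the three bounds above.

We set $v=w=0$ for $t\le0$. On $[3\tau_0,1]$ we set $v=0$ and continue $w$ by solving the linear equation. Let $\Theta=\bar\theta+v$. On $I_n$ with $n\ge2$, \eqref{layer_est} gives
\[
\|\pa_tv+L_{\bar\theta}v+u[v]\cdot\nabla v\|_{\calC^2}+\|w\|_{\calC^3}+\|\pa_tw\|_{\calC^3}\ls\la_n^{-1}.
\]
Together with Proposition \ref{prop_blow}, this proves the assertions about $\Theta$, and shows that $w\in\calC^1([-1,1];\calC^3)$.

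Finally, $w(3\tau_0)\ne0$. On compact subintervals of $(0,1]$ the linear equation has smooth coefficients, so its solutions are unique in both time directions. Thus $w(t)\ne0$ for every $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
With $\Theta$ and $w$ from Theorem \ref{thm_lin}, set
\[
\theta^\pm=\Theta\pm w,\qquad f=\pa_t\Theta+u[\Theta]\cdot\nabla\Theta+u[w]\cdot\nabla w.
\]
Then $f\in L^q(-1,1;\calC^\beta)$. For $t\ne0$,
\[
\pa_t\theta^\pm+u[\theta^\pm]\cdot\nabla\theta^\pm=f\pm(\pa_tw+L_\Theta w)=f.
\]
Since $\theta^\pm\in\calC([-1,1];\calC^\gamma)$, the equation also holds in the sense of distributions across $t=0$. Both solutions vanish at $t=-1$, and their difference is $2w$. Translating time by $1$ gives (i)--(iii).
\end{proof}

\end{document}
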